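\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\brac}[1]{\left\langle#1\right\rangle}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}

\title{Exact long-time asymptotics of planar coalescing random walks with mass-dependent rates}
\author{Claude}
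\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study coalescing random walks on $\ZZ^2$ in which a cluster of mass $m$ jumps at rate $m^{-\alpha}$. The plane is the critical dimension for this system, and the duality that solves the case $\alpha=0$ is lost when $\alpha>0$.

For $0<\alpha\le3/5$ and every bounded stationary ergodic initial state, we prove that Smoluchowski's theory becomes exact as $t\to\infty$, with a logarithmic correction to the collision rate. The density of clusters is asymptotic to a constant times $(\log t/t)^{1/(1+\alpha)}$, and the constant is identified. The rescaled configuration converges to a Poisson process marked by the self-similar profile of the singular kernel $x^{-\alpha}+y^{-\alpha}$. In particular, hard-threshold observables have explicit limits. No small parameter is assumed. The main step is a rigidity theorem: a statistically homogeneous solution of the coagulation-diffusion equation that starts from uniform dust is deterministic and constant in space.
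\end{abstract}

\section{Introduction}

Smoluchowski's coagulation equation models a well-mixed population of clusters that merge in pairs. If $c_t$ is the distribution of their masses, then for bounded measurable $f$,
\begin{equation}\label{eq:SCE}
\frac{\dd}{\dd t}\brac{f,c_t}=\frac12\iint K(x,y)\,[f(x+y)-f(x)-f(y)]\,c_t(\dd x)\,c_t(\dd y).
\end{equation}
For point-like clusters with diffusivity $m^{-\alpha}$, the predicted kernel is a multiple of
\[
K_\alpha(x,y)=x^{-\alpha}+y^{-\alpha}.
\]

The particle system behind this prediction is the following. Each site of $\ZZ^2$ is empty or carries one cluster. A cluster of mass $m$ jumps to each neighbouring site at rate $m^{-\alpha}$. If that site is occupied, the two clusters merge and their masses add. We write $\eta_t(x)$ for the mass at site $x$ at time $t$.

\paragraph{Context and objective.}
Baudelet and Catellier \cite{BC} recently proved that the Marcus--Lushnikov process with kernel $K_\alpha$ approximates \eqref{eq:SCE} with a weak error of order $1/N$, for smooth observables and on bounded time intervals. Their motivation is a spatial model, and the event that at least two clusters exceed a given mass. Neither is covered by their analysis. In the Marcus--Lushnikov process, as in \eqref{eq:SCE}, perfect mixing is assumed from the outset.

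For the spatial system at a fixed initial density, mixing has to be proved. Physical arguments place the critical dimension at two \cite{KR,Ley}. Below it, fluctuations change the exponents. In the plane, the number of clusters within one diffusion length grows only like $\log t$, and mean-field theory is expected to survive with logarithmic corrections. For $\alpha=0$, the density was found by Bramson and Griffeath \cite{BG} and the Poisson limit by Arratia \cite{Arr}. Both works use duality with the voter model. For $\alpha>0$, the motion of a cluster depends on everything it has absorbed, and this tool is not available. We address the following question.

\begin{center}
\emph{Does the equation with kernel $K_\alpha$ give the exact long-time behaviour\\ of the planar particle system?}
\end{center}

\paragraph{Main result.}
The answer is yes for $0<\alpha\le3/5$. This range contains the Stokes--Einstein exponents $1/2$ and $1/3$, for which the diffusivity is the inverse radius of a disc or a ball of mass $m$.

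\begin{theorem}[Informal statement]
Let the initial mass per site be $\rho$, and set
\begin{equation}\label{eq:S}
S(t)=\left(\frac{4\pi(1+\alpha)\rho\,t}{\log t}\right)^{\frac1{1+\alpha}}.
\end{equation}
Measure masses in units of $S(t)$ and areas in units of $S(t)/\rho$. As $t\to\infty$, the clusters converge to a Poisson process of intensity $\dd z\,\Phi(\dd m)$, where $\Phi$ is a self-similar profile of \eqref{eq:SCE} with kernel $K_\alpha$ that depends only on $\alpha$. Moreover
\[
\PP(\eta_t(0)>0)\sim\brac{1,\Phi}\,\frac{\rho}{S(t)}.
\]
\end{theorem}

At large scales the system is described by a coagulation-diffusion equation. All clusters start with infinitesimal rescaled mass, so this equation runs through infinitely many scales before any positive time. It could amplify microscopic noise into lasting spatial structure, and Gronwall's lemma cannot exclude this. We exclude it with two opposite inequalities. The first says that spatial fluctuations cannot speed up coagulation, once it is integrated in time. The second says that they strictly speed up a suitable weighted average of it. Hence there are no fluctuations.

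\paragraph{Related work.}
The mean-field theory is surveyed in \cite{Ald,Ley}, and its well-posedness is treated in \cite{Nor}. Existence of self-similar profiles is proved in \cite{FL}, and partial uniqueness results in \cite{CM}. The transforms $\brac{1-e^{-qm},c}$ used below are those with which Menon and Pego \cite{MP} treated the solvable kernels.

Two lines of rigorous work are closest to ours. Van den Berg and Kesten \cite{BK1,BK2} obtained exact density asymptotics without duality, for randomly coalescing walks in dimension at least three whose motion does not depend on mass. Hammond and Rezakhanlou \cite{HR1,HR2} derived the coagulation-diffusion equation with mass-dependent diffusivities, in the plane among other cases. They work in a kinetic limit, where the interaction range vanishes and each particle has a bounded number of collisions. Here the system is fixed and the number of collisions diverges. Renormalization group predictions for constant rates in the plane are given in \cite{KRZ}. For extended clusters with size-dependent rates, see \cite{BPS,BPSS}. To our knowledge, exact asymptotics in the plane were not known for any $\alpha>0$.

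We borrow several tools. Computing collision rates with a Green function, and exploiting the monotonicity of the heat kernel in the diffusivity, follow Hammond and Rezakhanlou \cite{HR1,HR3,Ham}. Lemma~\ref{lem:energy} is a particle version of the duality estimate of Pierre and Schmitt \cite{PS}. The pairing argument in Lemma~\ref{lem:small} and the final comparison with free walks are in the spirit of \cite{BG,Arr}.

\paragraph{Outline.}
Section~\ref{sec:main} gives the definitions, the statements and the plan of proof. Section~\ref{sec:pde} treats the limit equation and Section~\ref{sec:particles} the particle system. They are combined in Section~\ref{sec:proofs}. Two computations with special functions are left to the appendices.

\section{Definitions, assumptions, and main results}\label{sec:main}

\subsection{Notation}

We fix $0<\alpha\le3/5$ and set
\[
a(m)=m^{-\alpha},\qquad \sigma(t)=t^{1/(1+\alpha)},\qquad f_q(m)=1-e^{-qm}.
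\]
Note that $f_q(m+m')=f_q(m)+f_q(m')-f_q(m)f_q(m')$. Constants $C$ may change from line to line. They never depend on the scaling parameters $M$ and $\mu$ introduced later.

Let $\Delta_1f(x)=\sum_{|e|=1}(f(x+e)-f(x))$ on $\ZZ^2$. Let $p_u(x)$ be the transition kernel of the walk it generates, and let $g_\lambda=\int_0^\infty e^{-\lambda u}p_u\dd u$, so that $(\lambda-\Delta_1)g_\lambda=\one_{\{0\}}$. We use the local limit theorem and the following standard facts \cite{LL}. For $0<\lambda\le1$,
\begin{equation}\label{eq:green}
\begin{gathered}
g_\lambda\le g_\lambda(0)=\frac1{4\pi}\log\frac1\lambda+O(1),\qquad \sum_xg_\lambda(x)=\frac1\lambda,\\
\sum_{x,e}|g_\lambda(x+e)-g_\lambda(x)|\le\frac C{\sqrt\lambda},\qquad
\sum_{x,e}|g_\lambda(x+e)-g_\lambda(x)|^2\le2g_\lambda(0).
\end{gathered}
\end{equation}
For $R\ge2$, the walk started within distance $2R$ of the origin visits it before time $R^2$ with probability at least $1/(C\log R)$.

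\subsection{Construction of the particle system}

Give each oriented edge $(x,y)$ a Poisson clock of rate one, with independent uniform marks in $[0,1]$. When the clock rings, a cluster of mass $m$ at $x$ moves to $y$ if the mark is below $a(m)$. The set of sites that can influence a given site during a bounded time is dominated by a Yule process. The process is therefore well defined and commutes with translations.

\begin{assumption}\label{ass}
The initial state $\eta_0:\ZZ^2\to\{0,1,\dots,b\}$, with $b<\infty$, is stationary and ergodic under translations and is independent of the clocks. Its mean is $\rho=\EE\eta_0(0)>0$.
\end{assumption}

The basic example is $\eta_0\equiv1$. Under Assumption~\ref{ass}, $\EE\eta_t(0)=\rho$, and all moments of $\eta_t(0)$ are bounded on bounded time intervals.

\subsection{The coagulation-diffusion equation}

The limit equation is \eqref{eq:SCE} with kernel $K_\alpha$ and an added diffusion term $a(m)\Delta_zc$. We test it against $f_q$. For measures $c_{t,z}$ on $(0,\infty)$, indexed by $t>0$ and $z\in\RR^2$, put
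\[
\phi(t,z)=\brac{f_q,c_{t,z}},\qquad \psi(t,z)=\brac{af_q,c_{t,z}}.
\]
The equation becomes $\partial_t\phi=\Delta\psi-\phi\psi$. A unit density of infinitesimal clusters corresponds to $\phi=q$.

\begin{definition}
A \emph{dust solution} is a measurable random family $(c_{t,z})$, defined up to null sets of $(t,z)$, with the following properties.
\begin{enumerate}[label=(D\arabic*)]
\item Its law is invariant under translations in $z$.
\item For almost every $t$, the mean $\bar c_t=\EE c_{t,z}$ satisfies $\brac{m,\bar c_t}=1$ and $\brac{m^p,\bar c_t}\le C\sigma(t)^{p-1}$ for $0\le p\le2$.
\item For each $q>0$, almost surely, $\phi\psi$ is locally integrable on $[0,\infty)\times\RR^2$, and for all $\theta\in C_c^\infty([0,\infty)\times\RR^2)$,
\begin{equation}\label{eq:weak}
q\int\theta(0,z)\dd z+\iint(\phi\,\partial_t\theta+\psi\,\Delta\theta)\dd z\dd t=\iint\theta\,\phi\psi\dd z\dd t .
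\end{equation}
\end{enumerate}
\end{definition}

For a stationary field defined only almost everywhere, the expectation means that of its average over a unit square. We write $\bar\phi=\EE\phi$ and $\bar\psi=\EE\psi$.

\subsection{Main results}

\begin{theorem}[Rigidity]\label{thm:rigid}
There is exactly one dust solution. It is deterministic, independent of $z$, and self-similar:
\begin{equation}\label{eq:selfsim}
\brac{f,c_t}=\frac1{\sigma(t)}\int f(\sigma(t)m)\,\Phi(\dd m).
\end{equation}
The measure $\Phi$ has no atoms, its moments of order $p\in[-\alpha,2]$ are finite, and $\brac{m,\Phi}=1$. The measures $c_t$ solve \eqref{eq:SCE} with kernel $K_\alpha$ for $t>0$.
\end{theorem}

\begin{theorem}[Long-time behaviour]\label{thm:main}
Let Assumption~\ref{ass} hold, and let $S(t)$ be given by \eqref{eq:S}.
\begin{enumerate}[label=(\roman*)]
\item Let $f$ be continuous on $(0,\infty)$, with $|f(m)|\le C(m^p+m^{p'})$ for some $p,p'\in(-\alpha,2)$. Then
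\[
\lim_{t\to\infty}\frac{S(t)}\rho\,\EE\left[f\left(\frac{\eta_t(0)}{S(t)}\right);\ \eta_t(0)>0\right]=\brac{f,\Phi}.
\]
In particular,
\[
\PP(\eta_t(0)>0)\sim\brac{1,\Phi}\,\rho^{\frac\alpha{1+\alpha}}\left(\frac{\log t}{4\pi(1+\alpha)\,t}\right)^{\frac1{1+\alpha}}.
\]
\item The point process
\[
\sum_{x:\,\eta_t(x)>0}\delta_{\left(x\sqrt{\rho/S(t)},\ \eta_t(x)/S(t)\right)}
\]
converges in law, for the vague topology on $\RR^2\times(0,\infty)$, to a Poisson process of intensity $\dd z\,\Phi(\dd m)$.
\end{enumerate}
\end{theorem}

This gives the limit of the threshold event of \cite{BC} in the spatial system.

\begin{corollary}\label{cor:threshold}
Let $D\subset\RR^2$ be bounded with boundary of measure zero, let $x_\star>0$, and put $\Lambda=|D|\,\Phi([x_\star,\infty))$. The probability that at time $t$ the region $\sqrt{S(t)/\rho}\,D$ contains at least two clusters of mass at least $x_\star S(t)$ converges to $1-(1+\Lambda)e^{-\Lambda}$.
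\end{corollary}

\begin{remark}
Setting formally $\alpha=0$ and $\Phi=e^{-m}\dd m$ gives the density $\log t/(4\pi t)$. This is the law of \cite{BG} for walks of total jump rate $4$. The restriction $\alpha\le3/5$ comes from Lemma~\ref{lem:positive}, and Section~\ref{sec:particles} only needs $\alpha<2/3$. We do not know whether the theorems hold for all $\alpha>0$, and we obtain no rate of convergence.
\end{remark}

\subsection{Outline and proof strategies}

\textbf{1. Rigidity.} Proposition~\ref{prop:upper} shows that the covariance of $\phi$ and $\psi$, integrated in time, is nonpositive for every $q$. Its proof follows the survival probability of a Brownian motion killed at rate $\phi$. Lemma~\ref{lem:positive} shows that the integral of this covariance against a power of $q$ is positive unless $c$ is deterministic. Uniqueness follows by applying this to a mixture of two solutions.

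\textbf{2. Kinetic limit.} Lemmas~\ref{lem:small} and~\ref{lem:energy} fix the mass scale up to constants. Lemma~\ref{lem:corr} bounds correlations of all orders. With these bounds, Proposition~\ref{prop:collision} identifies the collision rate, and every limit point of the rescaled system is a dust solution.

\section{The coagulation-diffusion equation started from dust}\label{sec:pde}

Let $c$ be a dust solution. By (D2), $\bar\phi\le q$ and $\bar\psi\le Cq\,\sigma(t)^{-\alpha}$, so both are integrable near $t=0$. Taking expectations in \eqref{eq:weak} with $\theta\ge0$ shows that $\EE[\phi\psi]$ is also integrable near $t=0$, and that $\bar\phi$ has the continuous version
\begin{equation}\label{eq:mean}
\bar\phi(t)=q-\int_0^t\EE[\phi\psi]\dd s .
\end{equation}

\subsection{An upper bound on the coagulation rate}

\begin{proposition}\label{prop:upper}
For all $q>0$ and $t>0$,
\[
\int_0^t\EE[\phi\psi]\dd s\le\int_0^t\bar\phi\,\bar\psi\dd s .
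\]
\end{proposition}

\begin{proof}
\textbf{Step 1: a survival probability.} Let $U\ge0$ be a smooth stationary random field on $\RR^2$ with $\EE U<\infty$, and let $r>0$. Let $X$ be an independent Brownian motion with generator $2\Delta$, with expectation $\mathbf E$. Define
\[
\mathcal Rg(z)=\int_0^\infty\mathbf E\left[g(z+X_u)\,e^{-ru-\int_0^uU(z+X_v)\dd v}\right]\dd u,\qquad h=r\,\mathcal R1 .
\]
The field $h$ is stationary and smooth, with $0<h\le1$. The Feynman--Kac formula and Jensen's inequality give
\begin{equation}\label{eq:h}
2\Delta h=Uh-r(1-h),\qquad \EE h\ge\frac r{r+\EE U}.
\end{equation}
If $g$ is integrable and jointly stationary with $U$, then translating by $X_u$ and reversing time gives $r\,\EE[\mathcal Rg]=\EE[hg]$. If $h'$ is built in the same way from $(U',r')$, the resolvent identity reads
\[
h'-h=\mathcal R\big[(r'-r)(1-h')-(U'-U)h'\big].
\]
Therefore
\begin{equation}\label{eq:dh}
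\begin{aligned}
r\,\EE[h'-h]&=(r'-r)\,\EE[h(1-h')]-\EE[hh'(U'-U)],\\
r\,\EE|h'-h|&\le|r'-r|+\EE|U'-U| .
\end{aligned}
\end{equation}

\textbf{Step 2: two inequalities.} By \eqref{eq:h} and $h(1-h)\le1/4$,
\[
\Delta(h^2)\ge2h\Delta h\ge Uh^2-\frac r4,\qquad
\Delta\big((1-h)^2\big)\ge-2(1-h)\Delta h\ge r(1-h)^2-\frac U4 .
\]
Let $V\ge0$ be smooth and jointly stationary with $U$, with $V$, $\nabla V$ and $\Delta V$ integrable. Fix a nonzero $\vartheta\ge0$ in $C_c^\infty(\RR^2)$. Test the first inequality against $\vartheta(z/R)V(z)$ and the second against $\vartheta(z/R)$, putting both derivatives on the test function. Take expectations, divide by $R^2$ and let $R\to\infty$. Since $h$ is bounded, the terms with derivatives of $\vartheta$ vanish, and we get
\begin{equation}\label{eq:two}
4\EE[h^2\Delta V]\ge4\EE[h^2UV]-r\,\EE V,\qquad 4r\,\EE(1-h)^2\le\EE U .
\end{equation}

\textbf{Step 3: the evolution.} Let $\chi_\varepsilon$ be a smooth, nonnegative, compactly supported mollifier in $z$. Put
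\[
U=\chi_\varepsilon*\phi,\qquad V=\chi_\varepsilon*\psi,\qquad W=\chi_\varepsilon*(\phi\psi).
\]
By \eqref{eq:weak}, $U$ has the version $U_t=q+\int_0^t(\Delta V-W)\dd s$. The map $t\mapsto U_t(0)$ is absolutely continuous and almost everywhere differentiable in $L^1(\PP)$. Let $r_t=q\exp(-\int_0^t\bar\psi\dd s)$, let $h_t$ be built from $(U_t,r_t)$, and set
\[
J(t)=r_t\,(3-4\EE h_t).
\]
Since $h_0=1/2$, we have $J(0)=q$. By \eqref{eq:h},
\[
J\le3r-\frac{4r^2}{r+\bar\phi}=\bar\phi-\frac{(\bar\phi-r)^2}{\bar\phi+r}\le\bar\phi .
\]
By \eqref{eq:dh}, $h_t(0)$ is continuous in $L^1(\PP)$, the function $J$ is absolutely continuous, and for almost every $t$,
\[
J'=r'\big(4\EE(1-h)^2-1\big)+4\EE[h^2(\Delta V-W)] .
\]
Insert $r'=-r\bar\psi$ and \eqref{eq:two}:
\[
J'\ge-\bar\psi(\bar\phi-r)-r\bar\psi+4\EE[h^2(UV-W)]\ge-\bar\phi\,\bar\psi-4\EE(W-UV)_+ .
\]
Integrating and using $J\le\bar\phi$,
\[
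\bar\phi(t)\ge q-\int_0^t\bar\phi\,\bar\psi\dd s-4\int_0^t\EE(W-UV)_+\dd s .
\]
As $\varepsilon\to0$, the fields $U,V,W$ converge to $\phi,\psi,\phi\psi$ in $L^1(\Omega\times[0,t]\times[0,1]^2)$. So $(W-UV)_+$ tends to zero in measure. It is dominated by the uniformly integrable family $W$, so the last integral tends to zero. Comparison with \eqref{eq:mean} ends the proof.
\end{proof}

\subsection{A positive definite form}

\begin{lemma}\label{lem:positive}
There are $\beta\in(0,1)$ and $\gamma\in(1,2)$ such that every nonzero signed measure $\nu$ on $(0,\infty)$ with $\brac{m^\beta,|\nu|}<\infty$ satisfies
\[
\int_0^\infty\brac{f_q,\nu}\brac{af_q,\nu}\,q^{-1-\gamma}\dd q>0 .
\]
\end{lemma}

\begin{proof}
Appendix~\ref{app:gamma} provides $\beta\in(\frac{1-\alpha}2,1-\alpha)$ such that
\begin{equation}\label{eq:gamma}
P(\xi):=\operatorname{Re}\left[\Gamma(-\beta-i\xi)\,\overline{\Gamma(-\beta-\alpha-i\xi)}\right]>0\qquad\text{for all }\xi\in\RR .
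\end{equation}
Put $\gamma=2\beta+\alpha$. The functions $q^{-\beta}\brac{f_q,\nu}$ and $q^{-\beta-\alpha}\brac{af_q,\nu}$ lie in $L^1\cap L^2(\dd q/q)$, by Minkowski's inequality. For $0<\operatorname{Re}s<1$,
\[
\int_0^\infty f_q(m)\,q^{-1-s}\dd q=-\Gamma(-s)\,m^s .
\]
Their Mellin transforms are therefore $-\Gamma(-\beta-i\xi)\hat\nu(\xi)$ and $-\Gamma(-\beta-\alpha-i\xi)\hat\nu(\xi)$, where $\hat\nu(\xi)=\brac{m^{\beta+i\xi},\nu}$. By Plancherel's theorem, the integral equals $\frac1{2\pi}\int P|\hat\nu|^2\dd\xi$. This is positive because $\hat\nu$ is continuous and not identically zero.
\end{proof}

\subsection{Uniqueness and self-similarity}\label{sec:unique}

We now prove Theorem~\ref{thm:rigid}, except for existence, which follows from Proposition~\ref{prop:limit}.

Fix $t>0$. By \eqref{eq:mean} and (D2),
\[
\int_0^t\EE[\phi\psi]\dd s=q-\bar\phi(t)\le C_t\min(q,q^2).
\]
For $0<p\le1$ we have $\bar\phi(s)\le Cq^p\sigma(s)^{p-1}$, so $\int_0^t\bar\phi\,\bar\psi\dd s\le C_{t,p}\,q^{1+p}$. Both time integrals are thus integrable against $q^{-1-\gamma}\dd q$. Fubini's theorem and Proposition~\ref{prop:upper} give
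\[
\int_0^t\EE\int_0^\infty(\phi-\bar\phi)(\psi-\bar\psi)\,q^{-1-\gamma}\dd q\dd s\le0 .
\]
Lemma~\ref{lem:positive}, applied to $\nu=c_{s,z}-\bar c_s$, forces $c_{s,z}=\bar c_s$ almost everywhere. So every dust solution is deterministic and independent of $z$.

Given two dust solutions, choose one of them by tossing a fair coin. The result is again a dust solution, hence deterministic. The two solutions therefore coincide.

For $\lambda>0$, the measures defined by $\brac{f,c^\lambda_t}=\lambda\brac{f(\cdot/\lambda),c_{\lambda^{1+\alpha}t}}$ also form a dust solution. By uniqueness, the continuous version of $\phi$ satisfies $\phi(t,q)=\lambda\phi(\lambda^{1+\alpha}t,q/\lambda)$ for all $t,q,\lambda>0$. Since these transforms determine the measure, this is \eqref{eq:selfsim}.

Let $q\to\infty$ in $\phi(s)-\phi(t)=\int_s^t\phi\psi\dd u$. We obtain
\[
\int_s^t\brac{1,c_u}\brac{a,c_u}\dd u=\brac{1,c_s}-\brac{1,c_t}<\infty,
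\]
so $\brac{a,\Phi}<\infty$. The time-integrated form of \eqref{eq:SCE} holds for $f=f_q$ and for $f=1$. By uniqueness of Laplace transforms of finite measures, it holds for all bounded measurable $f$. In particular, $c_t(\{x\})=\sigma(t)^{-1}\Phi(\{x/\sigma(t)\})$ is continuous in $t$. It is nonzero for at most countably many $t$, so it vanishes, and $\Phi$ has no atoms.\qed

\section{Estimates for the particle system}\label{sec:particles}

\subsection{Rescaling}

For a large real number $M$, define
\begin{equation}\label{eq:scales}
N=\frac{\log M}{4\pi},\qquad \ell^2=\frac{MN}\rho,\qquad T=M^\alpha\ell^2 .
\end{equation}
We measure mass in units of $M$, length in units of $\ell$ and time in units of $T$. The clusters then have positions $z_i\in\ell^{-1}\ZZ^2$ and masses $m_i$, and they jump to each neighbour at rate $\ell^2a_i$, where $a_i=a(m_i)$. We write $\Delta_\ell$ for the rescaled lattice Laplacian and $\int_\ell$ for $\ell^{-2}\sum_{z\in\ell^{-1}\ZZ^2}$. Set
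\[
c^M_t=\frac1N\sum_i\delta_{(z_i(t),m_i(t))},\qquad
\brac{f,\bar c^M_t}=\frac M\rho\,\EE\left[f\left(\frac{\eta_{Tt}(0)}M\right);\ \eta_{Tt}(0)>0\right].
\]
Then $\EE\brac{\theta(z)f(m),c_t^M}=(\int_\ell\theta)\brac{f,\bar c^M_t}$ and $\brac{m,\bar c^M_t}=1$. Put $n^M(t)=\brac{1,\bar c^M_t}$. The letter $B$ denotes a bounded open square.

We split each transition into two steps. First comes a \emph{move}, after which two clusters may share a site. If they do, a \emph{merger} follows at once. Moves are compensated, whereas mergers are summed pathwise. For $F(z,m)$ smooth and compactly supported in $z$, this gives
\begin{multline}\label{eq:ito}
\brac{F,c^M_t}-\brac{F,c^M_s}=\int_s^t\brac{a\Delta_\ell F,c^M_u}\dd u+\text{martingale}\\
+\frac1N\sum_{\text{mergers in }(s,t]}\big[F(z,m+m')-F(z,m)-F(z,m')\big].
\end{multline}
The variance of the martingale is at most $CN^{-1}\int_s^t\brac{a\sup_z|\nabla_zF|^2,\bar c^M_u}\dd u$.

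By translation invariance, moves do not change mean values. Summing over the mergers that take place in $B$ during $(s,t]$, we therefore have
\begin{equation}\label{eq:count}
\frac1N\EE\sum1\le C\big(n^M(s)-n^M(t)\big),\qquad \frac1N\EE\sum mm'\le C\brac{m^2,\bar c^M_t}.
\end{equation}

\subsection{A priori bounds}

\begin{lemma}\label{lem:small}
For $-\alpha<p\le1$, all large $M$ and $0<t\le T$, we have $\brac{m^p,\bar c^M_t}\le C_p\,\sigma(t)^{p-1}$.
\end{lemma}

\begin{proof}
We first use the original units. Fix $k\ge1$, call a cluster \emph{small} if its mass is at most $k$, and let $u(t)=\PP(0<\eta_t(0)\le k)$.

Let $t<t'$. Give a cluster that is small at time $t$ the weight $1/j$ if, at time $t'$, it belongs to a small cluster formed from $j$ clusters of time $t$. Give it weight $0$ otherwise. By translation invariance, the mean weight per site is $u(t')$. In particular, $u$ is nonincreasing.

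Suppose $u(t)>0$. Let $R\ge2$ be the least integer with $R^2u(t)\ge2$, so that $R^2\le8/u(t)$. Tile $\ZZ^2$ by squares of side $R$. In each square, group the small clusters into pairs, leaving at most one out. The mean number of pairs per site is at least $u(t)/4$.

Until the members of a pair merge, the difference of their positions is a time change of the walk generated by $\Delta_1$. Its clock runs at a speed of at least $k^{-\alpha}$ while both are small. Take $t'=t+k^\alpha R^2$. With probability at least $1/(C\log R)$, by time $t'$ the two have merged or one of them is no longer small. In that case the pair has total weight at most one. Hence
\[
u(t+k^\alpha R^2)\le u(t)\left(1-\frac1{C\log R}\right).
\]
To bring $u$ from $2^{-j}$ down to $2^{-j-1}$, we need at most $C(j+1)$ such steps, each of length at most $Ck^\alpha2^j$. Summing over $j$ gives $u(t)\le Ck^\alpha t^{-1}\log(2+t)$.

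In rescaled units, $\log(2+T^2)\le CN$ turns this into $\bar c^M_t((0,m])\le Cm^\alpha/t$ for $t\le T$. Summing over dyadic intervals, the masses below $\sigma(t)$ contribute at most $C_p\sigma(t)^{p+\alpha}/t=C_p\sigma(t)^{p-1}$ to the moment. The larger masses contribute at most $\sigma(t)^{p-1}\brac{m,\bar c^M_t}=\sigma(t)^{p-1}$.
\end{proof}

\begin{lemma}\label{lem:energy}
For every $t>0$ and every square $B$, with $C$ independent of $t$,
\[
\limsup_{M\to\infty}\ \sup_{s\le t}\brac{m^2,\bar c^M_s}\le C\sigma(t),\qquad
\limsup_{M\to\infty}\ \sup_{s\le t}\EE\brac{m\one_B,c^M_s}^2<\infty .
\]
\end{lemma}

\begin{proof}
We again start in the original units. For a stationary field $\zeta$, put $\mathcal E_\lambda(\zeta)=\EE[\zeta(0)\,(g_\lambda*\zeta)(0)]$. By the spectral representation of $\zeta$, this quadratic form is nonnegative, increases as $\lambda$ decreases, and satisfies
\begin{equation}\label{eq:spectral}
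\EE\big[(\lambda g_\lambda*\zeta)(0)^2\big]\le\lambda\,\mathcal E_\lambda(\zeta)\le\EE\zeta(0)^2 .
\end{equation}

Take $\zeta_t=\eta_t-\eta_0$. Moving a mass $k$ from $0$ to a neighbour $e$ changes the formal sum $\sum_{x,y}g_\lambda(x-y)\zeta(x)\zeta(y)$ by
\[
2k\big[(g_\lambda*\zeta)(e)-(g_\lambda*\zeta)(0)\big]+2k^2\big[g_\lambda(0)-g_\lambda(e)\big].
\]
Sum over $e$ and use $\Delta_1g_\lambda=\lambda g_\lambda-\one_{\{0\}}$. By translation invariance,
\[
\frac{\dd}{\dd t}\mathcal E_\lambda(\zeta_t)=2\EE\Big[\eta_t(0)^{1-\alpha}\Big(\eta_0(0)+(\lambda g_\lambda*\zeta_t)(0)-\lambda g_\lambda(0)\eta_t(0)\Big)\Big].
\]
The rearrangements are legitimate because $g_\lambda$ is summable and $\eta_t(0)$ has finite moments.

By \eqref{eq:spectral}, the right side is bounded above on bounded time intervals, uniformly in $\lambda$. The same is then true of $\mathcal E_\lambda(\zeta_t)$. Using \eqref{eq:spectral} again, the middle term is $O(\sqrt\lambda)$. Let $\lambda\to0$ and use monotonicity in $\lambda$. For every $\lambda>0$ we obtain
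\[
\mathcal E_\lambda(\zeta_t)\le2b\int_0^t\EE\eta_s(0)^{1-\alpha}\dd s .
\]

Now let $s\le t$ be rescaled times, and take $1/\lambda=\ell^2\sigma(t)$. By Lemma~\ref{lem:small},
\[
\int_0^{Tt}\EE\eta_u(0)^{1-\alpha}\dd u=\rho\ell^2\int_0^t\brac{m^{1-\alpha},\bar c^M_u}\dd u\le C\ell^2\sigma(t).
\]
Since $\mathcal E_\lambda(\eta_0)\le b^2/\lambda$, it follows that
\[
\sum_xg_\lambda(x)\,\EE[\eta_{Ts}(0)\eta_{Ts}(x)]\le2\mathcal E_\lambda(\zeta_{Ts})+2\mathcal E_\lambda(\eta_0)\le C\ell^2\sigma(t).
\]
All terms on the left are nonnegative. The term $x=0$ gives the first bound, because $g_\lambda(0)\sim N$. The second bound follows because $g_\lambda$ is bounded below on $\ell(B-B)$, uniformly for large $M$.
\end{proof}

\subsection{Correlation bounds}

Let $w(m)=m^{1-3\alpha/2}$. For fixed $q$, both $f_q$ and $af_q$ are bounded by $C(w\wedge1)$. Fix $0<t_0<t_1$ and a square $B$, and let $\EE_0$ be the conditional expectation given the past at time $t_0/2$.

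\begin{lemma}\label{lem:corr}
There is a random variable $\Xi\ge1$, measurable with respect to the past at time $t_0/2$, with $\EE\Xi\le C$ and the following property. At every time $t\in[t_0,t_1]$, for all $k\ge1$ and all $F\ge0$ supported in $B^k$,
\[
\EE_0\left[\frac1{N^k}\sum_{i_1,\dots,i_k\text{ distinct}}F(z_{i_1},\dots,z_{i_k})\,w(m_{i_1})\cdots w(m_{i_k})\right]\le\Xi^k\int_\ell\cdots\int_\ell F .
\]
\end{lemma}

\begin{proof}
We use the following fact, proved in Appendix~\ref{app:heat}:
\begin{equation}\label{eq:monotone}
u\mapsto u^{3/2}p_u(x)\quad\text{is nondecreasing for every }x\in\ZZ^2 .
\end{equation}
Divide the mass into labelled grains of size $1/M$. Fix distinct sites $y_1,\dots,y_k\in B$ and $k$ grains. Let $X_j(s)$ be the position of the $j$th grain, and let $A_j(s)$ be the value of $a$ for its cluster. For $s\le t$, consider
\[
\one_{\{\text{the grains lie in distinct clusters at time }s\}}\prod_{j=1}^kA_j(s)^{3/2}\,p_{\ell^2A_j(s)(t-s)}\big(\ell(y_j-X_j(s))\big).
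\]
By the heat equation, the compensator of the moves cancels the time derivative. A merger can only annul the indicator or decrease some $A_j$. By \eqref{eq:monotone}, it does not increase the product. This process is thus a bounded supermartingale.

Compare the times $t$ and $t_0/2$, sum over all choices of grains, and use $ma(m)^{3/2}=w(m)$. If $m(y)$ denotes the mass at site $y$ at time $t$, then one more use of \eqref{eq:monotone} gives
\[
\EE_0\prod_{j=1}^kw(m(y_j))\le\prod_{j=1}^kH(y_j),\qquad
H(y)=\left(\frac{2t_1}{t_0}\right)^{3/2}\sum_iw(m_i)\,p_{\ell^2a_it_1}\big(\ell(y-z_i)\big),
\]
where the sum runs over the clusters at time $t_0/2$. It remains to take $\Xi=1+\ell^2N^{-1}\sup_BH$ and bound its mean.

The kernel $p_u$ is a product of two unimodal one-dimensional kernels, each at most $Cu^{-1/2}$. Hence $\sum_x\sup_{y\in\ell B}p_u(y-x)\le C(1+\ell^2/u)$. By stationarity and Lemma~\ref{lem:small},
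\[
\EE\Xi\le1+C\brac{w\,(1+m^\alpha),\bar c^M_{t_0/2}}\le C .\qedhere
\]
\end{proof}

\subsection{The collision rate}

Fix $q>0$ and write $f_i=f_q(m_i)$. Define
\[
\phi^M_t=\frac1N\sum_if_i\,\delta_{z_i},\qquad \psi^M_t=\frac1N\sum_ia_if_i\,\delta_{z_i},\qquad
\CC^M(\theta)=\frac1N\sum_{\text{mergers}}\theta(t,z)f_q(m)f_q(m').
\]
For $\mu\ge1$, choose $\kappa_\mu\in C_c(\RR^2)$ within $L^1$-distance $1/\mu$ of the convolution kernel of $\mu(\mu-\Delta)^{-1}$. Then $\kappa_\mu*u\to u$ in $L^2$ as $\mu\to\infty$, for every $u\in L^2(\RR^2)$. For $\theta\in C_c^\infty((t_0,t_1)\times B)$, put
\[
Q_\mu(\phi,\psi)=\int\dd t\iint\kappa_\mu(z-z')\,\theta(t,z)\theta(t,z')\,\psi_t(\dd z)\,\phi_t(\dd z').
\]

\begin{proposition}\label{prop:collision}
For every $\delta>0$,
\[
\lim_{\mu\to\infty}\limsup_{M\to\infty}\PP\left(\left|\CC^M(\theta^2)-Q_\mu(\phi^M,\psi^M)\right|>\delta\right)=0 .
\]
\end{proposition}

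\begin{proof}
Let $G(z)=g_{\mu/\ell^2}(\ell z)$ and $D(z)=G(z)+\ell\max_{|e|=1}|G(z+e/\ell)-G(z)|$. Write $G_{ij}=G(z_i-z_j)$, and define $D_{ij}$ likewise. Away from the origin, $\Delta_\ell G=\mu G$. By \eqref{eq:green}, for fixed $\mu$ and large $M$,
\begin{equation}\label{eq:G}
\frac{G(0)}N\to1,\qquad\int_\ell G=\frac1\mu,\qquad\int_\ell D\le\frac C{\sqrt\mu},\qquad\int_\ell D^2\le CN .
\end{equation}
In the estimates below, all sums are over clusters in $B$.

\textbf{Step 1: a two-body identity.} With $\theta_i=\theta(t,z_i)$, set
\[
Y=\frac1{N^2}\sum_{i\ne j}G_{ij}\,\theta_if_i\,\theta_jf_j .
\]
This process vanishes at times $t_0$ and $t_1$. A merger of $i$ and $j$ at $z$ changes it by
\[
-\frac2{N^2}\,\theta(t,z)f_if_j\Big(G(0)\,\theta(t,z)+\sum_{k\ne i,j}G(z-z_k)\,\theta_kf_k\Big).
\]
Before a move, all clusters are at distinct sites. By the discrete product rule, the moves and the time dependence of $\theta$ produce the drift
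\[
\frac2{N^2}\sum_{i\ne j}\mu G_{ij}\,a_i\theta_if_i\,\theta_jf_j+O\Big(\frac1{N^2}\sum_{i\ne j}D_{ij}\,w(m_i)w(m_j)\Big).
\]
Consequently
\begin{equation}\label{eq:virial}
\frac{G(0)}N\,\CC^M(\theta^2)=\int_{t_0}^{t_1}\frac1{N^2}\sum_{i\ne j}\mu G_{ij}\,a_i\theta_if_i\,\theta_jf_j\dd t+R_1+R_2-R_3 .
\end{equation}
Here $R_1$ comes from the error in the drift, $R_2$ is the martingale part of the moves, and
\[
R_3=\frac1{N^2}\sum_{\text{mergers}}\theta(t,z)f_if_j\sum_{k\ne i,j}G(z-z_k)\,\theta_kf_k .
\]

\textbf{Step 2: the terms $R_1$ and $R_2$.} Lemma~\ref{lem:corr} and \eqref{eq:G} give $\EE_0|R_1|\le C\Xi^2\mu^{-1/2}$. A move of cluster $i$ has rate $\ell^2a_i$ and changes $Y$ by at most $C\ell^{-1}N^{-2}f_i\sum_{j\ne i}D_{ij}f_j$. Expand the square and apply Lemma~\ref{lem:corr} with two and three points:
\[
\EE_0R_2^2\le C\left(\frac{\Xi^2}{N^2}\int_\ell D^2+\frac{\Xi^3}N\Big(\int_\ell D\Big)^2\right)\le\frac{C\Xi^3}N .
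\]

\textbf{Step 3: the term $R_3$.} Choose $\tilde\theta\ge0$ in $C_c^\infty((t_0,t_1)\times B)$ equal to one on the support of $\theta$, and set
\[
Z=\frac1{N^3}\sum_{i,j,k\text{ distinct}}G_{ij}G_{ik}\,\tilde\theta_if_i\,\tilde\theta_jf_j\,\tilde\theta_kf_k .
\]
At a merger, the terms that contain both merging clusters disappear. The sum of the other terms does not increase, because $f_q$ is subadditive. A merger of $i$ and $j$ at $z$ therefore decreases $Z$ by at least
\[
\frac{G(0)}{N^3}\,\tilde\theta(t,z)^2f_if_j\sum_{k\ne i,j}G(z-z_k)\,\tilde\theta_kf_k .
\]
The total decrease caused by mergers is thus at least $|R_3|/C$. Since $Z$ vanishes at $t_0$ and $t_1$, the conditional mean of this decrease equals that of the integrated drift. By the product rule, the drift is at most
\[
\frac C{N^3}\sum_{i,j,k\text{ distinct}}\big(\mu G_{ij}G_{ik}+D_{ij}D_{ik}\big)\,w(m_i)w(m_j)w(m_k).
\]
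Lemma~\ref{lem:corr} and \eqref{eq:G} give $\EE_0|R_3|\le C\Xi^3/\mu$.

\textbf{Step 4: conclusion.} By the local limit theorem, $\limsup_M\int_\ell|\mu G-\kappa_\mu|\le1/\mu$. By Lemma~\ref{lem:corr}, replacing $\mu G$ by $\kappa_\mu$ in \eqref{eq:virial} costs at most $C\Xi^2/\mu$ in conditional mean. For fixed $\mu$, adding the terms $i=j$ costs $O(\Xi/N)$. Finally, $\Xi$ is bounded in $L^1$, and so is $\CC^M(\theta^2)$ by \eqref{eq:count}. The result follows.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:rigid}}

In view of Section~\ref{sec:unique}, only existence is missing. It follows from the next result.

\begin{proposition}\label{prop:limit}
Every sequence $M\to\infty$ has a subsequence along which the processes $c^M$ can be realized on one probability space with the following property. There is a dust solution $c$ such that $c^M_t\to c_{t,z}(\dd m)\dd z$ vaguely on $\RR^2\times(0,\infty)$ for almost every $(\omega,t)$.
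\end{proposition}

\begin{proof}
\textbf{Step 1: compactness.} Let $F\in C_c^\infty(\RR^2\times(0,\infty))$ and $0<t_0<t_1$. By \eqref{eq:ito}, \eqref{eq:count} and Lemma~\ref{lem:small}, the process $\brac{F,c^M_t}$ on $[t_0,t_1]$ is the sum of a martingale that tends to zero and a process whose $BV$ norm is bounded in mean. It is therefore tight in $L^1([t_0,t_1])$.

Apply the theorems of Prokhorov and Skorokhod to a countable dense family of functions $F$, and extract a further subsequence. We obtain random Radon measures $c_t$ with $c^M_t\to c_t$ vaguely for almost every $(\omega,t)$.

By the second bound of Lemma~\ref{lem:energy}, $\brac{F,c^M_t}$ converges in $L^1(\Omega\times[t_0,t_1])$. Lemmas~\ref{lem:small} and~\ref{lem:energy} control the very small and very large masses. This convergence therefore extends to $F=\theta(z)f(m)$, with $\theta\in C_c(\RR^2)$ and $f$ as in Theorem~\ref{thm:main}(i). The limit inherits translation invariance, unit mean mass and the moment bounds. This gives (D1) and (D2).

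\textbf{Step 2: densities.} Let $\pi^M_t$ and $\pi_t$ be the spatial marginals of $(w\wedge1)c^M_t$ and $(w\wedge1)c_t$. Let $B'$ be a square with closure in $B$. For small $\varepsilon$, Lemma~\ref{lem:corr} gives
\[
\EE_0\int_{t_0}^{t_1}\!\!\int_{B'}(\chi_\varepsilon*\pi^M_t)^2\dd z\dd t\le C\Xi^2+\frac{C_\varepsilon\Xi}N,\qquad
\EE_0\int_{t_0}^{t_1}\pi^M_t(B)^3\dd t\le C\Xi^3 .
\]
By the first bound, the norms of $\chi_\varepsilon*\pi$ in $L^2([t_0,t_1]\times B')$ are bounded in probability, uniformly in $\varepsilon$. So $\pi$ almost surely has a density in $L^2_{\mathrm{loc}}((0,\infty)\times\RR^2)$. We may thus write $c_t=c_{t,z}(\dd m)\dd z$, and $\phi$ and $\psi$ are in $L^2_{\mathrm{loc}}$.

The second bound gives uniform integrability in time, so $Q_\mu(\phi^M,\psi^M)\to Q_\mu(\phi,\psi)$ in probability. Since $\phi,\psi\in L^2_{\mathrm{loc}}$, we also have $Q_\mu(\phi,\psi)\to\iint\theta^2\phi\psi$ almost surely as $\mu\to\infty$.

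\textbf{Step 3: the equation.} For $\theta\in C_c^\infty([0,\infty)\times\RR^2)$, let $L(\theta)$ be the left side of \eqref{eq:weak}, and put
\[
L^M(\theta)=\brac{\theta(0,\cdot),\phi^M_0}+\int_0^\infty\Big(\brac{\partial_t\theta,\phi^M_t}+\brac{\Delta_\ell\theta,\psi^M_t}\Big)\dd t .
\]
The first term converges to $q\int\theta(0,z)\dd z$, by the ergodic theorem and the boundedness of $\eta_0$. By Lemma~\ref{lem:small}, the times in $[0,\delta]$ contribute at most $C(\delta+\sigma(\delta))$ in mean to the integral. Hence $L^M(\theta)\to L(\theta)$ in probability. On the other hand, \eqref{eq:ito} shows that $L^M(\theta)-\CC^M(\theta)$ is a martingale term, which tends to zero in $L^2$.

If $\theta$ is supported in $\{t>0\}$, Proposition~\ref{prop:collision} and Step 2 give $L(\theta^2)=\iint\theta^2\phi\psi$. With $\tilde\theta$ as before, $4\theta=(\tilde\theta+\theta)^2-(\tilde\theta-\theta)^2$. So $L(\theta)=\iint\theta\phi\psi$ for all such $\theta$.

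If $\theta$ is supported in $[0,\delta]\times B$, then \eqref{eq:count}, Lemma~\ref{lem:energy} and Fatou's lemma give
\[
\EE|L(\theta)|\le\liminf_M\EE|\CC^M(\theta)|\le Cq^2\|\theta\|_\infty\,\sigma(\delta).
\]
Cut off a nonnegative test function near $t=0$ and let $\delta\to0$. By monotone convergence, $\phi\psi$ is locally integrable up to $t=0$ and \eqref{eq:weak} holds. Using a countable dense set of test functions, we obtain (D3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $c_t$ now denote the self-similar solution \eqref{eq:selfsim}, and let $n(t)=\brac{1,\Phi}/\sigma(t)$. By uniqueness, all limit points in Proposition~\ref{prop:limit} coincide. The convergence in Step 1 of its proof therefore holds along the whole family, on the original probability space. In particular, $n^M\to n$ in $L^1_{\mathrm{loc}}((0,\infty))$. Since $n^M$ is monotone and $n$ is continuous, the convergence is pointwise.

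For $F\in C_c^\infty(\RR^2\times(0,\infty))$ and $0<s<t$, \eqref{eq:ito} and \eqref{eq:count} give
\[
\EE\left|\brac{F,c^M_t}-\brac{F,c^M_s}\right|\le C\left(t-s+n^M(s)-n^M(t)+N^{-1/2}\right).
\]
Average over $s\in[t-\tau,t]$, then let $M\to\infty$ and $\tau\to0$. For every $t>0$, we obtain
\begin{equation}\label{eq:LLN}
\brac{F,c^M_t}\longrightarrow\iint F(z,m)\dd z\,c_t(\dd m)\qquad\text{in }L^1(\PP).
\end{equation}
By density, this holds for all continuous $F$ with compact support.

By \eqref{eq:scales}, $T=M^{1+\alpha}\log M/(4\pi\rho)$, so $M\sim S(T)$. It is thus enough to prove both assertions at the original time $T$, with $M$ in place of $S(T)$. Assertion (i) follows by taking expectations in \eqref{eq:LLN} at $t=1$. The tails are again controlled by Lemmas~\ref{lem:small} and~\ref{lem:energy}.

We turn to (ii). The unit of length there is $\sqrt{M/\rho}$, which equals $N^{-1/2}$ in rescaled coordinates. Fix $\tau\in(0,1)$. To each cluster present at time $1-\tau$, attach a \emph{free particle}. It copies the cluster until the first merger of that cluster. It then keeps its mass and continues with independent clocks. The free particles have constant jump rates and never jump simultaneously. Given the past at time $1-\tau$, they are therefore independent random walks.

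A cluster at time $1$ formed from $j\ge2$ clusters of time $1-\tau$ creates at most $j+1\le3(j-1)$ discrepancies between the true and the free configurations. By translation invariance, the two configurations differ in $N^{-1/2}B$ with probability at most
\begin{equation}\label{eq:discrepancy}
3|B|\big(n(1-\tau)-n(1)\big)+o(1).
\end{equation}

Let $F\ge0$ be continuous with compact support in $B\times(0,\infty)$. The conditional Laplace functional of the free configuration is $\prod_i(1-\varpi_i)$, where the product runs over the clusters at time $1-\tau$ and
\[
\varpi_i=\sum_{x\in\ZZ^2}p_{\ell^2a_i\tau}(x-\ell z_i)\left(1-e^{-F(x\sqrt{\rho/M},\,m_i)}\right)\le\frac CN .
\]
By the local limit theorem, uniformly for bounded $z_i$,
\[
N\varpi_i=\frac{e^{-|z_i|^2/(4a_i\tau)}}{4\pi a_i\tau}\int\left(1-e^{-F(y,m_i)}\right)\dd y+o(1).
\]
By stationarity, the clusters with $|z_i|>R$ contribute to $\sum_i\varpi_i$ a mean amount that tends to zero as $R\to\infty$, uniformly in $M$. Hence \eqref{eq:LLN} at time $1-\tau$ gives
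\[
\sum_i\varpi_i\longrightarrow\iint\left(1-e^{-F(y,m)}\right)\dd y\,c_{1-\tau}(\dd m)\qquad\text{in probability.}
\]
The free configuration thus converges to a Poisson process of intensity $\dd y\,c_{1-\tau}(\dd m)$. As $\tau\to0$, this intensity tends to $\dd y\,\Phi(\dd m)$ and the main term of \eqref{eq:discrepancy} tends to zero. This proves (ii).\qed

\subsection{Proof of Corollary~\ref{cor:threshold}}

The measure $\Phi$ has no atoms. By Theorem~\ref{thm:main}(ii), the number of rescaled clusters in $D\times[x_\star,R]$ therefore converges in law to a Poisson variable of mean $|D|\Phi([x_\star,R])$. By conservation of mass, the mean number in $D\times(R,\infty)$ is at most $C/R$. Letting $R\to\infty$ proves the claim.\qed

\appendix

\section{Proof of the Gamma function inequality}\label{app:gamma}

We prove \eqref{eq:gamma}. By symmetry we may take $\xi\ge0$. At $\xi=0$, both Gamma factors are negative, so $P(0)>0$. For $\xi>0$, we use
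\[
\operatorname{Im}\frac{\Gamma'}\Gamma(x+i\xi)=\sum_{n\ge0}\frac{\xi}{(x+n)^2+\xi^2}.
\]
It shows that the argument of the product in \eqref{eq:gamma} is, up to sign, $\Theta_{[\beta,\beta+\alpha]}(\xi)$, where
\[
\Theta_I(\xi)=\int_I\sum_{n\ge0}\frac\xi{(n-u)^2+\xi^2}\dd u .
\]
The integrand is positive. It is bounded uniformly for $\xi>0$ and $u\in[\frac1{10},\frac9{10}]$. For $\beta=\frac{1-\alpha}2+\varepsilon$ with $\varepsilon$ small, we have $[\beta,\beta+\alpha]\subset[\frac15,\frac45+\varepsilon]$, so
\[
\Theta_{[\beta,\beta+\alpha]}\le\Theta_{[1/5,4/5]}+C\varepsilon .
\]
It therefore suffices to show that $\sup_\xi\Theta_{[1/5,4/5]}<\pi/2$.

With $s=\frac15+i\xi$, the product that corresponds to this interval is
\[
\Gamma(-s)\Gamma(s-1)=\frac\pi{s(1-s)\sin\pi s}.
\]
Hence
\[
\Theta_{[1/5,4/5]}(\xi)=\arctan\left(\cot\frac\pi5\,\tanh\pi\xi\right)+\arctan\frac{3\xi/5}{4/25+\xi^2}.
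\]
This tends to $0$ as $\xi\to0$ and to $3\pi/10$ as $\xi\to\infty$. It is smaller than $\pi/2$ exactly when
\[
\frac35\cot\frac\pi5\,\tanh\pi\xi<\xi+\frac4{25\xi}.
\]
We have $\frac35\cot\frac\pi5<0.83$ and $\tanh\frac{3\pi}5<0.96$. For $\xi\le3/5$, the left side is below $0.797$ and the right side is at least $0.8$. For $\xi\ge3/5$, the left side is below $0.83$ and the right side is at least $13/15$. This proves the claim.\qed

\section{Monotonicity of the lattice heat kernel}\label{app:heat}

We prove \eqref{eq:monotone}. The kernel $p_u$ is a product of two factors $e^{-2u}I_k(2u)$, where $I_k$ is the modified Bessel function of integer order $k\ge0$. It is enough to show that
\[
y(v)=v\left(1-\frac{I_k'(v)}{I_k(v)}\right)\le\frac34\qquad\text{for all }v>0 .
\]
We have $y(0+)=-k\le0$, and $y\le v$ because $I_k'\ge0$. Bessel's equation gives
\[
y'=1-2y+\frac{y^2-k^2}v .
\]
Wherever $y\ge0$, this implies $y'\le1-y$. Thus $y\le1-e^{-v}<3/4$ for $v\le4/3$. If $y(v)=3/4$ at some $v>4/3$, then $y'(v)\le-\frac12+\frac9{16v}<0$. So $y$ cannot reach $3/4$ from below.\qed

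\end{document}
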